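\documentclass[11pt,twoside,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[inner=2.4cm,outer=2.4cm,top=2.8cm,bottom=2.8cm]{geometry}
\usepackage{titlesec}
\titleformat{\section}{\scshape\large\centering}{\thesection}{0.5em}{}
\titleformat{\subsection}{\scshape\centering}{\thesubsection}{0.4em}{}
\newcommand{\R}{\mathbb R}
\newcommand{\CD}{\mathsf{CD}}
\newcommand{\di}{\mathsf d}
\newcommand{\m}{\mathfrak m}
\newcommand{\de}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\ex}{ex}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
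\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{\textbf{Rectifiability of CD Spaces with Generic Tangent Norms}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
It is not known whether every $\CD(K,N)$ space is rectifiable. In this article I prove that this is true for generic tangent norms. For every $k$ and $N$ there is an open and dense set of $k$-dimensional norms, containing all the $\ell^p$ norms with $1<p<\infty$, with the following property: in any $\CD(K,N)$ space, the points whose Cheeger tangent norm lies in this set form a $k$-rectifiable set, on which the tangent space is almost everywhere unique and normed. Nothing is assumed on the branching of geodesics, on the density of the measure, or on the norms at the other points. I also show that almost every point of any $\CD(K,N)$ space has a tangent which is either a normed space, or is modelled on a norm with almost everywhere degenerate Hessian.
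\end{abstract}

The curvature dimension condition $\CD(K,N)$ of Lott--Villani \cite{LV} and Sturm \cite{St} makes sense in any metric measure space, and a basic problem is to understand what these spaces look like at small scales. For infinitesimally Hilbertian spaces there is a complete answer: they have Euclidean tangents \cite{GMR}, they are rectifiable \cite{MN}, and their dimension is constant \cite{BS}. The proofs rest on the splitting theorem \cite{G2}, which fails in general. Magnabosco \cite{M1,M2} showed that some of the conclusions fail as well, by constructing highly branching CD spaces of non-constant dimension.

Those examples are still rectifiable, and the rectifiability of general $\CD(K,N)$ spaces is one of the main open problems of the theory. The known results require information on the measure. Magnabosco, Mondino and Rossi \cite{MMR}, together with the recent failure of the CD condition in sub-Finsler Carnot groups \cite{MR}, obtain rectifiability when the measure has positive and finite $n$-densities and the metric tangents are unique. Li \cite{Li} obtains it, already under the measure contraction property, when the upper $N$-density is finite.

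In this work I use a different datum, which is always available. By Cheeger's theorem \cite{Ch}, almost every point $x$ of a $\CD(K,N)$ space carries a finite dimensional normed space $T_xX$. In general this norm says nothing about rectifiability: it is Euclidean in the Heisenberg group, and one dimensional in the Laakso spaces. I will show that in a CD space a generic norm forces the blow-ups to coincide with $T_xX$.

\medskip
\noindent The main results, valid in every $\CD(K,N)$ space, are the following:
\begin{itemize}
\item there is an open and dense set $\mathcal U_{k,N}$ of $k$-dimensional norms such that $\{x: T_xX\in\mathcal U_{k,N}\}$ is $k$-rectifiable, with measure absolutely continuous with respect to $\mathscr H^k$ and with unique normed tangents (Theorem \ref{thm:main});
\item the set $\mathcal U_{k,N}$ contains every $\ell^p$ norm with $1<p<\infty$, and every $C^2$ norm when $k=2$; being open, it also contains polyhedral norms, whose geodesics branch;
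\item when $k>N-1$, the same conclusion holds for every norm with nondegenerate Hessian on a set of positive measure (Theorem \ref{thm:dichotomy});
\item almost every point has a tangent which is either a normed space, or has a constant tangent norm with almost everywhere degenerate Hessian (Theorem \ref{thm:dichotomy}).
\end{itemize}
This does not solve the whole problem. It confines the tangent norms of any counterexample to a closed nowhere dense set, but I do not know whether this set is empty. In particular I do not know whether it contains the $\ell^\infty$ norm used in \cite{M1}.

There are two difficulties. The first is that no Bochner inequality is available. I replace it with a variational problem in which both marginals of a transport are free and are penalized by the entropy. This is a form of doubling of variables, related in spirit to the interplay between Hopf--Lax semigroup and Laplacian found by Mondino and Semola \cite{MS} in the Hilbertian case. It shows that the translation in a curved direction preserves a quadratic energy, as happens for smooth Finsler manifolds in the splitting theorem of Ohta \cite{Oh}. A second order blow-up of the dual norm is also the starting point of \cite{MR}. The second difficulty is that differentials may oscillate along a blow-up sequence, so that the limit could have more directions than $T_xX$. The same variational problem turns out to exclude the oscillations, one direction at a time.

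The first section collects the known results I need. The second one introduces the relevant norms and a calculus on sequences of spaces. Section \ref{sec:lemmas} contains two lemmas on Kantorovich potentials, and in Section \ref{sec:entropy} I combine them with the convexity of the entropy. In Section \ref{sec:flows} I construct the translation flows, and in Section \ref{sec:flat} I use them to prove that the limit spaces are flat. The results listed above are deduced in the last section.

\section{Preliminary Notions}

\subsection{Curvature Dimension Bounds}

All metric measure spaces $(X,\di,\m)$ are complete and separable, are not a single point, and $\m$ is locally finite with full support. The $\CD(K,N)$ condition, with $K\in\R$ and $N\in(1,\infty)$, is meant in the sense of \cite{St}. I only use the following consequences, see \cite{St,Vi}. A $\CD(K,N)$ space is proper and geodesic, satisfies the Bishop--Gromov inequality, has negligible spheres, and has Hausdorff dimension at most $N$. After normalizing the measure of a unit ball, these spaces form a compact class for the pointed measured Gromov--Hausdorff convergence. They satisfy $\CD(K,\infty)$: any two measures with finite second moment and finite entropy $\Ent(\rho\m)=\int\rho\log\rho\de\m$ are joined by an optimal geodesic plan whose marginals satisfy
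\begin{equation}\label{eq:CD}
\Ent(\mu_\tau)\le(1-\tau)\Ent(\mu_0)+\tau\Ent(\mu_1)-\tfrac K2\tau(1-\tau)W_2^2(\mu_0,\mu_1).
\end{equation}
Let $\lip f(x)=\limsup_{y\to x}|f(y)-f(x)|/\di(x,y)$, and let $(f)_B$ be the mean of $f$ on $B$. By \cite[Theorem 1.1]{Ra}, every ball $B$ of radius $R$ and every Lipschitz $f$ satisfy
\begin{equation}\label{eq:PI}
\big(|f-(f)_B|\big)_B\le CR\,(\lip f)_{2B},
\end{equation}
where $C$ depends only on $N$ and on an upper bound for $K^-R^2$.

\subsection{Charts and Tangent Norms}

A $k$-dimensional \emph{chart} is a Borel set $U$ of positive measure with a Lipschitz map $\varphi:X\to\R^k$ such that, for every Lipschitz $f$ and almost every $x\in U$, there is a unique covector $Df(x)$ with $\lip(f-Df(x)\cdot\varphi)(x)=0$. For almost every $x\in U$ the formula $|\xi|_{x,*}=\lip(\xi\cdot\varphi)(x)$ defines a norm on covectors, and $\lip f=|Df|_{x,*}$. The \emph{tangent norm} is its dual, and $T_xX$ denotes $\R^k$ with this norm.

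\begin{theorem}[Cheeger {\cite[Theorems 4.38, 6.1 and 3.7]{Ch}}]\label{thm:cheeger}
A $\CD(K,N)$ space is covered by countably many charts, up to a null set. Moreover, for every Lipschitz function $f$:
\begin{enumerate}
\item $\lip f$ is the minimal weak upper gradient of $f$; in particular it coincides almost everywhere with the descending slope of $f$, which is an upper gradient;
\item for almost every $x$, as $R\to0$,
\[
\big((\lip f)^2\big)_{B_R(x)}-\inf_h\big((\lip(f+h))^2\big)_{B_R(x)}\longrightarrow0,
\]
where $h$ varies among the Lipschitz functions with compact support in $B_R(x)$.
\end{enumerate}
\end{theorem}

\subsection{Blow-ups}

Let $V=(\R^k,|\cdot|)$ be a normed space and $(Y,\di,\m)$ a proper metric measure space. I call a map $\pi:Y\to V$ \emph{ruled} if it is $1$-Lipschitz and, for every $w\in V$, there is a Radon measure on $Y\times Y$ with both marginals equal to $\m$, concentrated on
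\[
\cT_w=\{(y,x):\pi(x)-\pi(y)=w,\ \di(y,x)=|w|\}.
\]
In this case for every $y$ and $w$ there is $x$ with $(y,x)\in\cT_w$, because $\m$ has full support. Hence an injective ruled map is an isometry onto $V$, and it sends $\m$ to a multiple of the Lebesgue measure. Taking weak limits of the measures on $Y\times Y$, one sees that being ruled is preserved when the spaces, the maps and the norms converge.

A \emph{blow-up} of a chart at $x$ is a limit $(Y,\pi)$ of the pointed spaces $(X,\di/R_i,\m/\m(B_{R_i}(x)),x)$ and of the maps $(\varphi-\varphi(x))/R_i$, with $R_i\to0$. The space $Y$ is called a tangent of $X$ at $x$, and it is a $\CD(0,N)$ space.

\begin{theorem}[Cheeger--Kleiner--Schioppa \cite{CKS}]\label{thm:CKS}
At almost every point $x$ of a chart, every blow-up map $\pi:Y\to T_xX$ is ruled.
\end{theorem}

\noindent The blow-up theorem of \cite{CKS} states that $\pi$ is a metric submersion and that, for each unit vector $v$, the limit measure is an integral of arclength measures of lines along which $\pi$ has constant velocity $v$. Translating along these lines gives the measures required above. Since $\pi$ is onto and Lipschitz, every chart has dimension $k\le N$.

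\section{Definition of the Norms and of the Limit Spaces}

Fix $V=(\R^k,|\cdot|)$, with dual norm $|\cdot|_*$, and put $H=\frac12|\cdot|_*^2$.

\begin{definition}
A covector $\xi$ with $|\xi|_*=1$ is \emph{nondegenerate} if
\[
H(\xi+p)=H(\xi)+p\cdot v+\tfrac12A(p,p)+o(|p|_*^2)
\]
for a vector $v$, its \emph{velocity}, and a positive definite form $A$, its \emph{Hessian}. The space $V$ is \emph{curved} if it has $k$ nondegenerate covectors whose velocities $v_1,\dots,v_k$ are linearly independent. It is \emph{umbilical} if they can be chosen so that their Hessians have the form
\begin{equation}\label{eq:umb}
A_i=\alpha_iA_0+\beta_i\,v_i\otimes v_i,\qquad \alpha_i>0,\quad\beta_i\in\R,
\end{equation}
for one positive definite form $A_0$.
\end{definition}

\noindent By homogeneity $|v|=\xi\cdot v=1$ and $A(\xi,\cdot)=v$. The covector $-\xi$ is nondegenerate too, with velocity $-v$ and Hessian $A$. The convex functions
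\[
H_\eps(p)=\eps^{-2}\big[H(\xi+\eps p)-H(\xi)-\eps\, p\cdot v\big]
\]
converge locally uniformly to $\frac12A(p,p)$ as $\eps\to0$, and
\begin{equation}\label{eq:quad}
c|p|_*^2\le H_\eps(p)\le C|p|_*^2\qquad\text{for all $p$ and all $\eps>0$}.
\end{equation}
Indeed it suffices to consider $\eps=1$. The bounds hold near $0$ by definition and near infinity by the growth of $H$, and $H_1>0$ away from $0$ by convexity.

\begin{lemma}\label{lem:norms}
The $\ell^p$ norms with $1<p<\infty$ are umbilical, and the umbilical norms are dense. If the Alexandrov Hessian of $H$ is invertible on a set of positive measure, then $V$ is curved, and it is umbilical when $k=2$.
\end{lemma}

\begin{proof}
For $\ell^p$, at the covectors proportional to $(\pm1,\dots,\pm1)$ the function $H$ is smooth, and its Hessian has the form \eqref{eq:umb} with $A_0$ the standard scalar product.

Let $Q$ be the dual unit ball of any norm and $E$ the smallest centered Euclidean ball containing it. For $0<\delta<1$, the boundary of $Q\cap(1-\delta)E$ contains an open piece of a Euclidean sphere. This body therefore defines an umbilical norm, which tends to the given one as $\delta\to0$.

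Suppose that the Hessian is invertible on a set of positive measure. If $\eta\cdot\nabla H$ vanished on this set for some $\eta\ne0$, then $\eta$ would be in the kernel of the Hessian at almost all its points. Thus $V$ is curved. If $k=2$, take two distinct nondegenerate covectors close to each other. Then $\xi_1\cdot v_2$ and $\xi_2\cdot v_1$ belong to $(0,1)$, by \eqref{eq:quad}. Choose $c_1,c_2>0$ with $c_1\xi_2\cdot v_1=c_2\xi_1\cdot v_2$. The formula $A_0(\xi_i,\cdot)=c_iv_i$ defines a positive definite form. Both $A_0$ and $A_i$ make $\xi_i$ orthogonal to the line $\ker v_i$, and this gives \eqref{eq:umb}.
\end{proof}

To obtain an open set of norms I need to blow up different spaces at the same time.

\begin{definition}
A sequence of pointed $\CD(-1/j,N)$ spaces $(X_j,\di,\m_j,o_j)$, with $\m_j(B_1(o_j))=1$ and with charts $(U_j,\varphi_j)$, is \emph{modelled on $V$} if:
\begin{enumerate}
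\item[(M1)] the maps $\varphi_j$ are equi-Lipschitz, and $(X_j,\varphi_j)$ converges to a space $(Y,\di,\m,o)$ with a ruled map $\pi:Y\to V$;
\item[(M2)] $(1-\frac1j)|\cdot|_*\le|\cdot|_{x,*}\le(1+\frac1j)|\cdot|_*$ on $U_j$, and $\m_j(B_R(o_j)\setminus U_j)\to0$ for every $R$;
\item[(M3)] $\int D_jf_j\de\m_j\to0$ for every test sequence $(f_j)$.
\end{enumerate}
Here $D_j$ is the differential in the chart, set equal to $0$ outside $U_j$. A \emph{test sequence} is a sequence of equi-Lipschitz and uniformly bounded functions, supported in $B_R(o_j)$ for one $R$.
\end{definition}

Such a sequence is fixed until the end of Section \ref{sec:flat}, and the convergence is realized in a proper metric space $Z$. Limits in $j$ are taken along a fixed nonprincipal ultrafilter. In this way bounded sequences of numbers, locally bounded and locally equi-Lipschitz sequences of functions, and tight sequences of measures have a limit.

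Consider the sequences $(g_j)$ of uniformly bounded Borel functions, supported in $B_R(o_j)$ for one $R$, with the seminorm $\|g\|^2=\lim_j\int g_j^2\de\m_j$. Let $\cH$ be their Hilbert completion. It also contains the locally uniformly bounded sequences whose $L^2$ norms outside $B_R(o_j)$ tend to $0$ as $R\to\infty$, uniformly in $j$. Multiplication by a uniformly bounded sequence is a bounded operator on $\cH$. Restricting functions of $C_c(Z)$ to $X_j$ gives an isometric inclusion $L^2(Y)\subset\cH$, and I denote by $\Pi$ the orthogonal projection onto $L^2(Y)$. One should think of $g-\Pi g$ as the oscillating part of $g$.

A test sequence with limit $f$ determines the pair $(f,(D_jf_j))\in L^2(Y)\times\cH^k$. Let $\cG$ be the closure of the linear space of these pairs, and put
\[
\cD=\{f:(f,P)\in\cG\text{ for some }P\},\qquad\cN=\{P:(0,P)\in\cG\}.
\]
A positive definite form $A$ on covectors gives a Hilbert norm $\|\cdot\|_A$ on $\cH^k$. For $f\in\cD$ let $P_Af$ be the element of least norm with $(f,P_Af)\in\cG$. It is characterized by being $A$-orthogonal to $\cN$, so it depends linearly on $f$. Finally put $\cE_A(f)=\|P_Af\|_A^2$, and $\cE_A=+\infty$ outside $\cD$. This quadratic form is lower semicontinuous in $L^2(Y)$, because $\cG$ is weakly closed.

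\begin{lemma}\label{lem:calculus}
For $(f,P)\in\cG$, the function $Df:=\Pi P$ depends only on $f$. Moreover:
\begin{enumerate}
\item $\int hDf\de\m=-\int fDh\de\m$ for $f,h\in\cD$, and $Df=0$ on every open set where $f$ is constant;
\item $\Lip_c(Y)\subset\cD$, with $|Df|_*\le C\Lip(f)$; if $f\in\cD$ has compact support and $\eta$ is a covector, then $(\eta\cdot\pi)f\in\cD$, with differential $(\eta\cdot\pi)Df+f\eta$;
\item if $f\in\cD$ then $|f|\in\cD$; if moreover $f\ge0$, then $(f,P_Af)$ is a limit of pairs given by nonnegative test sequences;
\item if $(f,Df)\in\cG$, then every ball $B\subset Y$ of radius $R$ satisfies
\begin{equation}\label{eq:PIY}
\big(|f-(f)_B|\big)_B\le CR\,\big(|Df|_*^2\big)_{2B}^{1/2},\qquad C=C(N,V).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Every $f\in\Lip_c(Y)$ is the limit of a test sequence, with comparable Lipschitz constant and supported near the support of $f$: it suffices to extend $f$ to $Z$. In particular $\cD$ is dense. By (M3) and the Leibniz rule, $\langle h,P\rangle=-\langle f,Q\rangle$ for the pairs $(f,P),(h,Q)$ of two test sequences, hence for all pairs in $\cG$. This proves the first claim and the integration by parts. If $f$ is constant near the support of a test sequence with pair $(h,Q)$, then $\langle f,Q\rangle=0$ by (M3), which completes 1.

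The bound in 2 follows from $|\langle h,P\rangle|\le\sup_j\|D_jf_j\|_\infty\|h\|_{L^1}$, for $h\in C_c(Z)$. For the product rule, multiply the test sequences by a truncation of $\eta\cdot\varphi_j$ at a large level. This operation extends continuously to $\cG$, and $D_j(\eta\cdot\varphi_j)=\eta$ on $U_j$.

For 3, approximate $(f,P_Af)$ with test sequences $(f^n_j)_j$ and replace them with $(|f^n_j|)_j$. This does not change the norms of the differentials, so a subsequence of the new pairs converges weakly to some $(|f|,P)\in\cG$ with $\|P\|_A\le\|P_Af\|_A$. If $f\ge0$, minimality gives $P=P_Af$, and the convergence is strong.

For 4, let $\chi\in C_c(Z)$ be equal to $1$ near the closure of $2B$. Passing to the limit in \eqref{eq:PI} and using (M2), the left hand side of \eqref{eq:PIY} is at most $CR\,\m(2B)^{-1/2}\|\chi P\|$ for the pair $(f,P)$ of any test sequence. This extends to $\cG$ by continuity. Now take $P=Df$ and let $\chi$ decrease to the indicator function of the closure of $2B$.
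\end{proof}

\section{Preliminary Lemmas on Potentials}\label{sec:lemmas}

From now on $\xi$ is a nondegenerate covector with velocity $v$ and Hessian $A$, and $t>0$, $\eps\in(0,1)$ are fixed. Write $r=\di(\cdot,o_j)$. By the Bishop--Gromov inequality, for large $j$,
\begin{equation}\label{eq:vol}
\int e^{-r/2}\de\m_j\le C,\qquad \m_j(B_1(y))\ge e^{-C(1+r(y))}.
\end{equation}
A \emph{weight} is a sequence of equi-Lipschitz functions $\psi_j$, with $\psi_j-r$ uniformly bounded, whose limit $\psi$ satisfies $\int e^{-\psi}\de\m=1$. Fix a weight, put $u=\xi\cdot\varphi_j$, and define on $X_j\times X_j$
\[
\ex(y,x)=\frac{\di(y,x)^2}{2t}-u(x)+u(y)+\frac t2,\qquad c(y,x)=2\psi_j(y)+\frac{\ex(y,x)}\eps .
\]
The same formulas define $\ex$ and $c$ on $Y\times Y$, with $u=\xi\cdot\pi$. There $\ex\ge0$, since $\pi$ is $1$-Lipschitz, and $\ex=0$ on $\cT_{tv}$.

The next lemma solves, in dual form, the problem of minimizing $\int c\de\sigma+\Ent(\mu_0)+\Ent(\mu_1)$ among all plans $\sigma$, with free marginals $\mu_0,\mu_1$.

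\begin{lemma}\label{lem:potentials}
For large $j$ there are functions $a,b$ on $X_j$ and a number $\lambda$ such that $\mu_0=e^a\m_j$ and $\mu_1=e^b\m_j$ are probability measures,
\begin{equation}\label{eq:dual}
a(y)+b(x)+c(y,x)\ge\lambda\qquad\text{for all }y,x\in X_j,
\end{equation}
and every $W_2$-optimal plan from $\mu_0$ to $\mu_1$ is concentrated where equality holds. There is $C$, depending on $\eps$ but not on $j$, such that $|\lambda|\le C$, the functions $a,b$ are bounded by $C(1+R)$ and $C(1+R)$-Lipschitz on $B_R(o_j)$, and
\begin{equation}\label{eq:tails}
\mu_0(r>R)+\mu_1(r>R)\le Ce^{-R/4}.
\end{equation}
\end{lemma}

\begin{proof}
Maximize $\lambda$ among the triples satisfying \eqref{eq:dual}, with $a,b$ Borel, $\int e^a\de\m_j\le1$ and $\int e^b\de\m_j\le1$. Notice that
\begin{equation}\label{eq:coercive}
c(y,x)\ge2r(y)+\frac{\di(y,x)^2}{4t\eps}-C\ge r(y)+r(x)-C.
\end{equation}
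Taking $a=b=-r-C$ shows that the supremum is at least $-C$. On the diagonal \eqref{eq:dual} gives $e^{(a+b)/2}\ge C^{-1}e^{\lambda/2}e^{-r}$, so it is at most $C$.

Take an admissible triple with $\lambda\ge-C$. By \eqref{eq:vol}, every ball $B_1(y)$ contains a point where $a\le C(1+r(y))$, and one where $b\le C(1+r(y))$. Then \eqref{eq:dual} gives $a,b\ge-C(1+r)$. Replace $a$ with the smaller function
\[
\tilde a(y)=\sup_x\,[\lambda-b(x)-c(y,x)].
\]
By the previous bounds and \eqref{eq:coercive}, $|\tilde a|\le C(1+r)$, and for $y\in B_R(o_j)$ the supremum can be restricted to $x\in B_{C(1+R)}(o_j)$. So $\tilde a$ is $C(1+R)$-Lipschitz on $B_R(o_j)$. The same can then be done with $b$. The Arzel\`a--Ascoli theorem and Fatou's lemma give a maximizer with the required bounds, and by maximality $\int e^a\de\m_j=\int e^b\de\m_j=1$.

Let $\kappa=\min\{1,a(y)+b(x)+c(y,x)-\lambda\}$, and let $\alpha,\beta$ be bounded and continuous with $\alpha(y)+\beta(x)\le\kappa(y,x)$. For $s\in[0,1]$ the functions $a-s\alpha$ and $b-s\beta$ satisfy \eqref{eq:dual}. Normalizing them and using maximality,
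\[
\log\int e^{-s\alpha}\de\mu_0+\log\int e^{-s\beta}\de\mu_1\ge0.
\]
Differentiating at $s=0$ gives $\int\alpha\de\mu_0+\int\beta\de\mu_1\le0$. By Kantorovich duality there is a plan $\sigma$ from $\mu_0$ to $\mu_1$ with $\int\kappa\de\sigma=0$.

By \eqref{eq:coercive}, $e^{a(y)}e^{b(x)}\le Ce^{-r(y)-r(x)}$ for $\sigma$-almost every $(y,x)$. If $r(y)+r(x)>R$, it follows that either $e^{a(y)}\le Ce^{-R/4}e^{-r(y)/2}$ or $e^{b(x)}\le Ce^{-R/4}e^{-r(x)/2}$. By \eqref{eq:vol}, both events have $\sigma$-measure at most $Ce^{-R/4}$, which proves \eqref{eq:tails}. Finally, put
\begin{equation}\label{eq:potentials}
u_0=u+\eps(a+2\psi_j),\qquad u_1=u-\eps b+\eps\lambda-t/2.
\end{equation}
Then \eqref{eq:dual} reads $u_1(x)-u_0(y)\le\di(y,x)^2/2t$. These functions are integrable and $\sigma$ realizes equality, so the optimal plans are exactly the plans that realize equality.
\end{proof}

The second lemma is a pointwise version of the metric Brenier theorem of \cite{AGS} and of the first order differentiation formula of \cite{G1}. Write $\mathsf h(F)=\frac12(\lip F)^2$.

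\begin{lemma}\label{lem:first}
Let $u_0,u_1$ be locally Lipschitz functions on a $\CD(K,N)$ space, with $u_1(x)-u_0(y)\le\di(y,x)^2/2t$ for all $y,x$. There is a null set such that the following holds for every geodesic $\gamma$ which starts outside it and realizes equality at $(y,x)=(\gamma_0,\gamma_1)$. The length of $\gamma$ is $\ell=t\lip u_0(\gamma_0)$, and for every locally Lipschitz $g$ and every $\theta>0$
\[
\liminf_{\tau\downarrow0}\frac{g(\gamma_\tau)-g(\gamma_0)}\tau\ge-\frac t\theta\big[\mathsf h(u_0-\theta g)-\mathsf h(u_0)\big](\gamma_0).
\]
\end{lemma}

\begin{proof}
For every $y$ it holds $u_0(y)-u_0(\gamma_0)\ge(\ell^2-\di(y,\gamma_1)^2)/2t$. Hence the descending slope of $u_0$ at $\gamma_0$ is at most $\ell/t$, and the lower derivative of $u_0\circ\gamma$ at $0$ is at least $\ell^2/t$. By Theorem \ref{thm:cheeger}, $\lip u_0(\gamma_0)=\ell/t$ outside a null set. The upper derivative of $(u_0-\theta g)\circ\gamma$ at $0$ is at most
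\[
\ell\lip(u_0-\theta g)(\gamma_0)\le t\,\mathsf h(u_0-\theta g)(\gamma_0)+\ell^2/2t .
\]
Subtracting the two estimates gives the claim, because $\ell^2/2t=t\,\mathsf h(u_0)(\gamma_0)$.
\end{proof}

\section{How to Use Convexity of the Entropy}\label{sec:entropy}

Let $a,b,\lambda,\mu_0,\mu_1$ be given by Lemma \ref{lem:potentials}; their dependence on $j$ and $\eps$ will often be omitted. Put
\[
p_0=D_j(a+2\psi_j),\qquad p_1=-D_jb,\qquad z=2D_j\psi_j .
\]
On $U_j$ the potentials \eqref{eq:potentials} satisfy $D_ju_i=\xi+\eps p_i$. Notice that $z$ is bounded uniformly in $j$ and $\eps$. For $s\in(0,1]$ define
\[
G_s(p,z)=\frac{H_\eps(p+s(z-p))-H_\eps(p)}s .
\]
By convexity, $G_s(p,z)\le G_1(p,z)=H_\eps(z)-H_\eps(p)$.

\begin{prop}\label{prop:entropy}
For every $s\in(0,1]$ it holds
\begin{align}
\lim_j\,[\Ent(\mu_1)-\Ent(\mu_0)]&\ge-t\eps\lim_j\int G_s(p_0,z)\de\mu_0,\label{eq:start}\\
\lim_j\,[\Ent(\mu_0)-\Ent(\mu_1)]&\ge-t\eps\lim_j\int G_s(p_1,0)\de\mu_1.\label{eq:end}
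\end{align}
\end{prop}

\begin{proof}
Let $\boldsymbol\eta$ be an optimal geodesic plan from $\mu_0$ to $\mu_1$ satisfying \eqref{eq:CD}. By Jensen's inequality $\Ent(\mu_\tau)\ge\int a\de\mu_\tau$, with equality at $\tau=0$. Therefore
\[
\Ent(\mu_1)-\Ent(\mu_0)+\frac{W_2^2(\mu_0,\mu_1)}{2j}\ge\int\frac{a(\gamma_\tau)-a(\gamma_0)}\tau\de\boldsymbol\eta(\gamma).
\]
The integrand is bounded in absolute value by $C(1+r(\gamma_0)+r(\gamma_1))^2$. By \eqref{eq:tails} I can let $\tau\to0$ with Fatou's lemma, and $W_2(\mu_0,\mu_1)$ is bounded in $j$. Lemma \ref{lem:first}, with $g=a$ and $\theta=\eps s$, then gives
\[
\lim_j\,[\Ent(\mu_1)-\Ent(\mu_0)]\ge-\frac t{\eps s}\lim_j\int\big[\mathsf h(u_0-\eps sa)-\mathsf h(u_0)\big]\de\mu_0 .
\]
Since $D_ja=p_0-z$, by (M2) the last integrand equals
\[
H\big(\xi+\eps p_0+\eps s(z-p_0)\big)-H(\xi+\eps p_0)=-\eps s\,v\cdot D_ja+\eps^2s\,G_s(p_0,z),
\]
up to an error bounded by $C(1+r)^2(1/j+\mathbf 1_{X_j\setminus U_j})$. The integral of the error tends to $0$, by (M2), \eqref{eq:tails} and the local bound on $a$. Moreover $\int D_ja\de\mu_0=\int D_j(e^a)\de\m_j\to0$, by (M3) applied to cutoffs of $e^a$ and by \eqref{eq:tails}. This proves \eqref{eq:start}.

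For \eqref{eq:end}, reverse the geodesics and apply Lemma \ref{lem:first} with $-u_1$ in place of $u_0$ and with $g=b$. This time, up to an error of the same kind,
\[
\mathsf h(u_1+\eps sb)-\mathsf h(u_1)=\eps s\,v\cdot D_jb+\eps^2s\,G_s(p_1,0),
\]
and the conclusion follows in the same way.
\end{proof}

\begin{corollary}\label{cor:bounds}
There is a constant $C$, independent of $\eps$, such that
\[
\lim_j\Big[\int|p_0|_*^2\de\mu_0+\int|p_1|_*^2\de\mu_1\Big]\le C\qquad\text{and}\qquad\lim_j\lambda\ge-C\eps .
\]
\end{corollary}

\begin{proof}
The first bound follows from \eqref{eq:quad}, adding \eqref{eq:start} and \eqref{eq:end} with $s=1$. For the second one, integrate the equality in \eqref{eq:dual} against an optimal plan $\sigma_j$:
\[
\lambda=[\Ent(\mu_1)-\Ent(\mu_0)]+2\Big[\Ent(\mu_0)+\int\psi_j\de\mu_0\Big]+\frac1\eps\int\ex\de\sigma_j .
\]
The limit of the first term is at least $-C\eps$, by \eqref{eq:start} with $s=1$. The second bracket is at least $-\log\int e^{-\psi_j}\de\m_j$, which tends to $0$. The last term has a nonnegative limit, because of \eqref{eq:tails} and because $\ex\ge0$ on $Y\times Y$.
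\end{proof}

\section{Definition of the Flows}\label{sec:flows}

Let $\rho_0^\eps$ and $\rho_1^\eps$ be the limits on $Y$ of $e^a$ and $e^b$. They are probability densities, by \eqref{eq:tails}. Put $f=e^{-\psi/2}$.

\begin{prop}\label{prop:flow}
There is a group $(\Phi_t)_{t\in\R}$ of measure preserving transformations of $Y$, defined up to null sets, such that $(y,\Phi_t(y))\in\cT_{tv}$ for almost every $y$. The group associated with $-\xi$ is $(\Phi_{-t})$. Writing $T_tf=f\circ\Phi_{-t}$, for every weight and every $t>0$
\begin{equation}\label{eq:convergence}
\sqrt{\rho_0^\eps}\to f\quad\text{and}\quad\sqrt{\rho_1^\eps}\to T_tf\qquad\text{in $L^2(Y)$, as }\eps\to0 .
\end{equation}
\end{prop}

\begin{proof}
Let $\sigma$ be any measure on $\cT_{tv}$ with both marginals equal to $\m$; one exists because $\pi$ is ruled. Pass to the limit in \eqref{eq:dual}. Since $\ex=0$ on $\cT_{tv}$, Corollary \ref{cor:bounds} gives
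\[
\sqrt{\rho_0^\eps(y)\rho_1^\eps(x)}\ge e^{-C\eps}f(y)^2\qquad\text{on }\cT_{tv}.
\]
The $\sigma$-integral of the left hand side is at most $1$, while $\int f(y)^2\de\sigma=1$. Hence the left hand side converges to $f(y)^2$ in $L^1(\sigma)$, and
\[
\int\Big(\sqrt{\rho_0^\eps(y)}-\sqrt{\rho_1^\eps(x)}\Big)^2\de\sigma\le2-2e^{-C\eps}\longrightarrow0 .
\]
It follows that $\sqrt{\rho_0^\eps}\to f$ in $L^2(Y)$, and that $\sqrt{\rho_1^\eps(x)}\to f(y)$ in $L^2(\sigma)$. In particular $f(y)$ coincides $\sigma$-almost everywhere with a function of $x$, which does not depend on $\sigma$.

Apply this to countably many weights whose limits separate the points of $Y$. Then $y$ is $\sigma$-almost everywhere a function of $x$, which again does not depend on $\sigma$. So $\sigma$ is unique. The same argument for $-\xi$, applied to the transpose of $\sigma$, shows that $x$ is a function of $y$. Thus $\sigma$ is induced by an invertible measure preserving map $\Phi_t$, and \eqref{eq:convergence} holds. Put $\Phi_{-t}=\Phi_t^{-1}$. For $t,t'>0$ the graph of $\Phi_t\circ\Phi_{t'}$ lies in $\cT_{(t+t')v}$, so the group law follows from uniqueness.
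\end{proof}

The next statement is the core of the article. Its two conclusions correspond to the two difficulties described in the introduction.

\begin{prop}\label{prop:energy}
For every $f\in\cD$ and $t\in\R$,
\[
\cE_A(T_tf)=\cE_A(f)\qquad\text{and}\qquad v\cdot P_Af\in L^2(Y).
\]
\end{prop}

\begin{proof}
Fix $t>0$, and $c_0>0$ such that $A(p,p)\ge c_0(v\cdot p)^2$ for every $p$. Given a weight, let $f=e^{-\psi/2}$ and $P=(D_je^{-\psi_j/2})=(-\frac14e^{-\psi_j/2}z)$. Using cutoffs, $(f,P)\in\cG$. I will show that
\begin{equation}\label{eq:key}
\cE_A(T_tf)+c_0\|v\cdot P-\Pi(v\cdot P)\|^2\le\|P\|_A^2 .
\end{equation}

\emph{Step 1: weak limits.} Consider the elements of $\cH^k$
\[
Q_0^\eps=(-\tfrac12e^{a/2}p_0),\qquad Q_1^\eps=(-\tfrac12e^{b/2}p_1)=(D_je^{b/2}),\qquad P^\eps=(-\tfrac14e^{a/2}z).
\]
By \eqref{eq:convergence}, $P^\eps\to P$. By Corollary \ref{cor:bounds}, along a sequence $\eps\to0$ the $Q_i^\eps$ converge weakly to some $Q_i$. Cutoffs and \eqref{eq:tails} show that $(\sqrt{\rho_1^\eps},Q_1^\eps)\in\cG$, so $(T_tf,Q_1)\in\cG$.

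I will use the following remark. Suppose that $W^\eps=(e^{a/2}\theta_j^\eps)$ is bounded in $\cH$ and that $\lim_j\int|\theta_j^\eps|\de\mu_0\to0$ as $\eps\to0$. Then $W^\eps\rightharpoonup0$. Indeed, if $g$ is a uniformly bounded sequence, then $\langle W^\eps,g\sqrt{\rho_0^\eps}\rangle\to0$, hence $\langle W^\eps,gf\rangle\to0$ by \eqref{eq:convergence}. The elements $gf$ are dense in $\cH$, because $f>0$. The same holds with $b,\mu_1,T_tf$ in place of $a,\mu_0,f$.

\emph{Step 2: the energy inequality.} Choose $\Lambda_\eps\to\infty$ so slowly that $H_\eps(p)-\frac12A(p,p)\to0$ uniformly for $|p|_*\le\Lambda_\eps$. Let $\bar p=p$ if $|p|_*\le\Lambda_\eps$, and $\bar p=0$ otherwise. For fixed $s$, uniformly in $p$ and in bounded $z$,
\[
G_s(p,z)\le A(\tfrac z2,\tfrac z2)-A(\bar p-\tfrac z2,\bar p-\tfrac z2)+Cs(1+|p|_*^2)+o(1)\qquad\text{as }\eps\to0 .
\]
For $|p|_*\le\Lambda_\eps$ this follows by replacing $H_\eps$ with its limit. Otherwise the first two terms cancel, and $G_s(p,z)\le H_\eps(z)-H_\eps(p)\le0$ by \eqref{eq:quad}.

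Define $\bar Q_i^\eps$ as $Q_i^\eps$, with $\bar p_i$ in place of $p_i$. Adding \eqref{eq:start} and \eqref{eq:end}, and using the last inequality and Corollary \ref{cor:bounds}, I get
\[
\|\bar Q_1^\eps\|_A^2+\|\bar Q_0^\eps-P^\eps\|_A^2\le\|P^\eps\|_A^2+Cs+o(1).
\]
Since $\lim_j\int|p_i-\bar p_i|_*\de\mu_i\le C/\Lambda_\eps$, the remark shows that $\bar Q_i^\eps\rightharpoonup Q_i$. Letting $\eps\to0$ and then $s\to0$,
\begin{equation}\label{eq:sharp}
\|Q_1\|_A^2+\|Q_0-P\|_A^2\le\|P\|_A^2 .
\end{equation}

\emph{Step 3: $v\cdot Q_0$ does not oscillate.} Fix $\eps$, and let $\sigma_j$ be optimal plans from $\mu_0$ to $\mu_1$, with limit $\sigma$. By Lemma \ref{lem:first}, $\di(y,x)=t\lip u_0(y)$ for $\sigma_j$-almost every $(y,x)$. The potentials converge locally uniformly, and their limits realize equality $\sigma$-almost everywhere. So the same identity holds on the $\CD(0,N)$ space $Y$, with the limit $u_0^\infty$ of $u_0$. For every $\chi\in C_c(Z)$, by \eqref{eq:tails},
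\[
\lim_j\int(\lip u_0-\chi)^2\de\mu_0=\lim_j\int\Big(\frac{\di(y,x)}t-\chi(y)\Big)^2\de\sigma_j=\int(\lip u_0^\infty-\chi)^2\rho_0^\eps\de\m .
\]
The right hand side can be made arbitrarily small, thus $(e^{a/2}\lip u_0)\in L^2(Y)$. By (M2),
\[
S^\eps:=\Big(-\tfrac12e^{a/2}\,\frac{|\xi+\eps p_0|_*-1}\eps\Big)\in L^2(Y).
\]
By \eqref{eq:quad}, the difference between $(|\xi+\eps p|_*-1)/\eps$ and $v\cdot p$ is at most $C\min\{|p|_*,\eps|p|_*^2\}$. The remark and Corollary \ref{cor:bounds} give $S^\eps-v\cdot Q_0^\eps\rightharpoonup0$. Therefore $v\cdot Q_0\in L^2(Y)$, and
\[
\|Q_0-P\|_A^2\ge c_0\|v\cdot P-v\cdot Q_0\|^2\ge c_0\|v\cdot P-\Pi(v\cdot P)\|^2 .
\]
Together with \eqref{eq:sharp}, this proves \eqref{eq:key}.

\emph{Step 4: conclusion.} The set of pairs satisfying \eqref{eq:key} is closed and invariant under positive multiples. If $(f_j)$ is a nonnegative test sequence and $\delta>0$, then $-2\log(f_j+\delta e^{-r/2})$ is a weight up to an additive constant. Letting $\delta\to0$, inequality \eqref{eq:key} holds for the pair of $(f_j)$. By Lemma \ref{lem:calculus} it holds for $(f,P_Af)$, for every nonnegative $f\in\cD$. In particular $\cE_A(T_tf)\le\cE_A(f)$.

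The same inequality for $-\xi$, applied to $T_tf$, gives $\cE_A(f)\le\cE_A(T_tf)$. So equality holds and the second term in \eqref{eq:key} vanishes. This proves the statement for $f\ge0$. Since nonnegative functions span $\cD$, the general case follows by polarization and linearity.
\end{proof}

\section{Proof of Flatness}\label{sec:flat}

I say that the sequence \emph{does not oscillate} if $(f,Df)\in\cG$ for every $f\in\Lip_c(Y)$. By the continuity of $\Pi$, the same then holds for every $f\in\cD$. Since $\Pi$ vanishes on $\cN$, in this case $P_Af=Df$ and $\cE_A(f)=\int A(Df,Df)\de\m$ for every positive definite $A$.

\begin{prop}\label{prop:noosc}
A sequence modelled on an umbilical space does not oscillate.
\end{prop}

\begin{proof}
Let $f\in\cD$, let $A_i$ and $v_i$ be as in \eqref{eq:umb}, and put $P=P_{A_i}f$. By Proposition \ref{prop:energy}, $v_i\cdot P\in L^2(Y)$. For $Q\in\cN$ it holds $\Pi Q=0$, so $\langle v_i\cdot P,v_i\cdot Q\rangle=0$. Since $P$ is $A_i$-orthogonal to $\cN$, by \eqref{eq:umb} it is also $A_0$-orthogonal to $\cN$. This means that $P=P_{A_0}f$. Hence $v_i\cdot P_{A_0}f\in L^2(Y)$ for all $i$. The $v_i$ form a basis, so $P_{A_0}f=\Pi P_{A_0}f=Df$.
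\end{proof}

\begin{theorem}\label{thm:flat}
If $V$ is curved and the sequence does not oscillate, then $\pi:Y\to V$ is an isometry. In particular this holds whenever $V$ is umbilical.
\end{theorem}

\begin{proof}
Inequality \eqref{eq:PIY} now holds for every $f\in\cD$, and it has two standard consequences. First, by the telescoping argument \cite[Theorem 3.2]{HK}, a function with $|Df|_*\le L$ has a $CL$-Lipschitz representative. Second, let $f\in\Lip_c(Y)$ and let $y$ be a Lebesgue point of $Df$. Apply \eqref{eq:PIY} on small balls around $y$ to a cutoff of $f-Df(y)\cdot\pi$. The mean oscillation of this function on $B_R(y)$ is $o(R)$. Since it is Lipschitz and $\m$ is doubling,
\begin{equation}\label{eq:diff}
\lip(f-Df(y)\cdot\pi)(y)=0 .
\end{equation}

\emph{Step 1: the flows commute with $D$.} Consider a nondegenerate covector, with its flow. Let $f,h\in\cD$ have compact support, and let $g=\eta\cdot\pi$ for a covector $\eta$. By Lemma \ref{lem:calculus}, the bilinear form associated with $\cE_A$ satisfies
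\[
\cE_A(f,gh)-\cE_A(gf,h)=\int\big[hA(Df,\eta)-fA(\eta,Dh)\big]\de\m=2\int hA(\eta,Df)\de\m .
\]
The left hand side does not change if $f,h$ are replaced with $T_tf,T_th$. Indeed $T_t$ preserves $\cE_A$, it holds $T_tg=g-t\eta\cdot v$, and the constant cancels. Therefore
\[
\int T_th\,A(\eta,DT_tf)\de\m=\int hA(\eta,Df)\de\m=\int T_th\,A(\eta,T_tDf)\de\m .
\]
As $h$ and $\eta$ are arbitrary, $DT_tf=T_tDf$.

It follows that $T_t$ maps compactly supported $1$-Lipschitz functions to $C$-Lipschitz functions, with $C$ independent of $t\in\R$. Applying this to countably many truncated distance functions, $\Phi_t$ has a $C$-Lipschitz representative. For these representatives the group law and the relation $(y,\Phi_t(y))\in\cT_{tv}$ hold everywhere. In particular every $\Phi_t$ is $C$-bi-Lipschitz, and the orbits are lines.

\emph{Step 2: averaging.} Let $\Phi^1,\dots,\Phi^k$ be the flows of $k$ nondegenerate covectors with independent velocities $v_1,\dots,v_k$. Given $R>0$, put
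\[
M_if=\frac1R\int_0^Rf\circ\Phi_t^i\de t .
\]
This operator preserves $\Lip_c(Y)$, and it commutes with $D$ on it, by Step 1 and because $\cG$ is closed. The flow is measure preserving, so for almost every $y$ equation \eqref{eq:diff} holds at $\Phi^i_t(y)$ for almost every $t$. At these times the derivative of $t\mapsto f(\Phi_t^i(y))$ is $v_i\cdot Df(\Phi_t^i(y))$. Hence
\[
|v_i\cdot DM_if|=|f\circ\Phi_R^i-f|/R\le2\|f\|_\infty/R .
\]
Consequently $f_R=M_k\cdots M_1f$ satisfies $|v_i\cdot Df_R|\le2\|f\|_\infty/R$ for every $i$, and it is Lipschitz with constant $C\|f\|_\infty/R$.

\emph{Step 3: $\pi$ is injective.} Let $\pi(y)=\pi(y')$. For $\tau\in\R^k$ put $\Phi_\tau=\Phi^1_{\tau_1}\circ\dots\circ\Phi^k_{\tau_k}$, so that $f_R$ is the mean of $f\circ\Phi_\tau$ over $\tau\in[0,R]^k$. The maps $\Phi_\tau$ are uniformly bi-Lipschitz, and $\tau\mapsto\Phi_\tau(y)$ is Lipschitz. Comparing the images under $\pi$ gives $|\tau-\tau'|\le C\di(\Phi_\tau(y'),\Phi_{\tau'}(y))$. Therefore, for all $\tau,\tau'$,
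\[
\di(y',y)\le C\di(\Phi_\tau(y'),\Phi_\tau(y))\le C\big[\di(\Phi_\tau(y'),\Phi_{\tau'}(y))+|\tau-\tau'|\big]\le C_1\di(\Phi_\tau(y'),\Phi_{\tau'}(y)),
\]
with $C_1$ independent of $R$. Take $f=(1-\di(\cdot,S))^+$, where $S=\{\Phi_\tau(y):\tau\in[0,R]^k\}$. Then $f_R(y)=1$, while $f_R(y')\le1-\min\{1,\di(y,y')/C_1\}$. By Step 2, $\min\{1,\di(y,y')/C_1\}\le C\di(y,y')/R$. Letting $R\to\infty$ gives $y=y'$. So the ruled map $\pi$ is injective, hence an isometry.
\end{proof}

\section{Conclusions}

It remains to go back to a single $\CD(K,N)$ space $(X,\di,\m)$. I call a Borel set $S\subset X$ \emph{regularly $k$-rectifiable} if:
\begin{itemize}
\item it is covered, up to a null set, by countably many sets bi-Lipschitz to subsets of $\R^k$;
\item $\m|_S\ll\mathscr H^k$;
\item at almost every $x\in S$ the only tangent is $T_xX$, with a multiple of the Lebesgue measure.
\end{itemize}

\begin{lemma}\label{lem:rect}
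Let $(U,\varphi)$ be a $k$-dimensional chart. Then $U$ is regularly $k$-rectifiable, provided that
\begin{equation}\label{eq:lower}
\liminf_{y\to x}\frac{|\varphi(y)-\varphi(x)|}{\di(x,y)}>0\qquad\text{for almost every }x\in U.
\end{equation}
\end{lemma}

\begin{proof}
Almost all of $U$ is covered by the sets of those $x$ such that $|\varphi(y)-\varphi(x)|\ge\di(x,y)/n$ whenever $\di(x,y)<1/n$. Split the $n$-th set into pieces of diameter less than $1/n$; on each of them $\varphi$ is bi-Lipschitz. At a density point of a piece every blow-up map is bi-Lipschitz too, because $\m$ is locally doubling. By Theorem \ref{thm:CKS}, at almost every such point it is an isometry onto $T_xX$. Finally $\varphi_\#(\m|_U)\ll\mathscr L^k$ by \cite[Theorem 1.1]{DMR}, which gives $\m|_U\ll\mathscr H^k$.
\end{proof}

In the main theorem, the $k$-dimensional normed spaces are considered up to linear isometry, with the Banach--Mazur topology.

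\begin{theorem}\label{thm:main}
For every integer $k\ge1$ and every $N\in(1,\infty)$ there is an open and dense set $\mathcal U_{k,N}$ of $k$-dimensional normed spaces, containing all the umbilical ones, with the following property. For every $K\in\R$ and every $\CD(K,N)$ space $(X,\di,\m)$, the set $\{x\in X:T_xX\in\mathcal U_{k,N}\}$ is regularly $k$-rectifiable.
\end{theorem}

\begin{proof}
Let $V$ be umbilical. I claim that there is $\delta=\delta(V,N)>0$ such that \eqref{eq:lower} holds for every chart, in every $\CD(K,N)$ space, on which
\begin{equation}\label{eq:close}
(1-\delta)|\cdot|_*\le|\cdot|_{x,*}\le(1+\delta)|\cdot|_* .
\end{equation}
The theorem follows from the claim. Indeed, let $\mathcal U_{k,N}$ be the union over $V$ of the open sets of spaces that satisfy \eqref{eq:close} strictly, in suitable coordinates. It is dense by Lemma \ref{lem:norms}. Countably many spaces $V$ and countably many linear changes of the charts suffice to cover $\{x:T_xX\in\mathcal U_{k,N}\}$, so Lemma \ref{lem:rect} applies.

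Suppose that the claim is false. Then for every $j$ there are a space and a chart $(U,\varphi)$ satisfying \eqref{eq:close} with $\delta=1/j$, on which the lower limit in \eqref{eq:lower} is zero. I first make the Lipschitz constant of $\varphi$ independent of $j$. By \eqref{eq:close}, $\lip\varphi\le C(V)$ on $U$. Passing to a subset of positive measure and small diameter, I can assume that $\varphi|_U$ is $2C(V)$-Lipschitz. Replace $\varphi$ with an extension of $\varphi|_U$ whose Lipschitz constant depends only on $V$. The difference of the two maps has zero pointwise Lipschitz constant at the density points of $U$, so the norms and the lower limit do not change almost everywhere.

Choose a density point $x\in U$ at which the lower limit is zero, the tangent norm is approximately continuous, Theorem \ref{thm:CKS} holds, and part 2 of Theorem \ref{thm:cheeger} holds for $\xi\cdot\varphi$ for all rational $\xi$. By continuity the last property holds for all $\xi$. Take $y_i\to x$ with $|\varphi(y_i)-\varphi(x)|=o(\di(x,y_i))$, and rescale by $R_i=\di(x,y_i)$. A subsequence converges to a ruled map $\pi^j:Y^j\to T_xX$ which sends the base point and a point at distance $1$ from it to $0$.

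Next I check that, in the rescaled spaces, for every $R$
\begin{equation}\label{eq:div}
\sup\Big\{\Big|\int_U Df\de\m\Big|_*:\ \Lip(f)\le1,\ \operatorname{supp}f\subset B_R(x)\Big\}\longrightarrow0\qquad\text{as }i\to\infty .
\end{equation}
Let $\xi$ be a differentiability point of $H_x=\frac12|\cdot|_{x,*}^2$. By the choice of $x$, for each $s\in\R$ and uniformly in $f$,
\[
\int_{U\cap B_R(x)}\big[H_x(\xi+sDf)-H_x(\xi)\big]\de\m\ge-o(1)\qquad\text{as }i\to\infty .
\]
The left hand side is $s\nabla H_x(\xi)\cdot\int_UDf\de\m+o(s)$, uniformly in $i$ and $f$. Letting $i\to\infty$ and then $s\to0^\pm$, and recalling that the vectors $\nabla H_x(\xi)$ span $\R^k$, I obtain \eqref{eq:div}.

Now let $X_j$ be the rescaled space for an index $i=i(j)$ so large that: it is a $\CD(-1/j,N)$ space; the measure of $B_j(x)\setminus U$, and the supremum in \eqref{eq:div} with $R=j$, are at most $1/j$; together with its chart, it is $1/j$-close to $(Y^j,\pi^j)$. A subsequence of $X_j$ converges to some $(Y,\pi)$, which is also the limit of $(Y^j,\pi^j)$. So $\pi:Y\to V$ is ruled, and the subsequence is modelled on $V$. But $\pi$ has two points at distance $1$ in the same fiber, against Theorem \ref{thm:flat}.
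\end{proof}

For instance, a $\CD(K,N)$ space is rectifiable if almost every tangent norm is an $\ell^p$ norm, where the dimension and the exponent $p\in(1,\infty)$ may vary arbitrarily from point to point. The Hilbertian part of any $\CD(K,N)$ space is rectifiable, whatever happens on its complement. By Lemma \ref{lem:norms} the same holds for the two dimensional part with $C^2$ norms, since their dual spheres contain an arc of positive curvature.

Condition \eqref{eq:umb} was used only to exclude oscillations. When they are absent for another reason, it is enough that the norm is curved.

\begin{theorem}\label{thm:dichotomy}
Let $(X,\di,\m)$ be a $\CD(K,N)$ space.
\begin{enumerate}
\item If $k>N-1$, every Borel set on which $T_xX$ is $k$-dimensional and curved is regularly $k$-rectifiable.
\item Almost every $x\in X$ has a tangent $Y$ which either is a normed space, or admits a global chart $\pi:Y\to V$ with constant tangent norm $V$, where the Hessian of $\frac12|\cdot|_*^2$ has zero determinant almost everywhere.
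\end{enumerate}
\end{theorem}

\begin{proof}
Let $\pi:Y\to V$ be a ruled blow-up, with $\dim V=k$, and suppose that all the charts of $Y$ have dimension at most $k$. Since $\lip(\xi\cdot\pi)=|\xi|_*$ everywhere, the components of $\pi$ have independent differentials in every chart. So $(Y,\pi)$ is itself a chart, with tangent norm $V$.

Let $f\in\Lip_c(Y)$ and $w\in V$. The integral of $(f(x)-f(y))/t$ against a measure on $\cT_{tw}$ with both marginals $\m$ is zero. Letting $t\to0$, dominated convergence gives $\int w\cdot Df\de\m=0$, where $D$ is the differential of this chart. Hence the constant sequence $X_j=Y$ is modelled on $V$. It does not oscillate, because for the constant test sequence $f_j=f$ the sequence $(D_jf_j)$ belongs to $L^2(Y)^k$. If $V$ is curved, Theorem \ref{thm:flat} shows that $\pi$ is an isometry.

In case 1 the charts of every blow-up have dimension at most $N<k+1$. So at almost every point of the set all blow-up maps are isometries. This gives \eqref{eq:lower}, and Lemma \ref{lem:rect} applies.

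For 2, recall that for almost every $x$ the tangents of a tangent at $x$, at any of its points, are again tangents of $X$ at $x$ \cite[Theorem 3.2]{GMR}. Among all the charts of all the tangents at such a point $x$, take one of maximal dimension $k\le N$. Blow it up at a point where Theorem \ref{thm:CKS} holds. The result $Y$ is a tangent of $X$ at $x$, so its charts have dimension at most $k$ and the argument above applies. If $V$ is curved, then $Y$ is isometric to $V$. Otherwise the Hessian is degenerate almost everywhere, by Lemma \ref{lem:norms}.
\end{proof}

Two cases escape these arguments. For a curved norm which is not umbilical, each direction is free of oscillations only for its own minimizer $P_Af$, and I cannot compare the minimizers of different forms. For a norm without nondegenerate covectors, such as $\ell^\infty$ in dimension at least two, there is no quadratic energy to start from, and Theorem \ref{thm:main} reaches it only if it is close enough to an umbilical norm. Whether $\mathcal U_{k,N}$ can be taken to be the set of all norms is exactly the rectifiability problem for $\CD(K,N)$ spaces, and it remains open.

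\end{document}
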